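\documentclass[11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\So}{\mathcal S_0}
\newcommand{\F}{\mathcal F}
\newcommand{\hcp}{\mathrm{hcp}}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{Step #1.}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{\bf\Large Crystallization of paranematic colloids in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ identical spheres in a liquid crystal above the nematic-to-isotropic transition, described by the nonlinear Landau--de Gennes energy in $\R^3$. The spheres are free to move, subject to a hard-core constraint, and otherwise interact only through the order parameter.

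For spheres that are large compared with the coherence length, and under an explicit condition on the material constants, we prove that the ground state is the hexagonal close packing. This packing gives the exact minimal energy per particle and is the only periodic minimizer. In a cluster of nearly minimal energy, all but $O(N^{2/3})$ particles have its local structure. The face-centred cubic packing loses by an exponentially small amount, whose order we determine. No linearization or pairwise approximation is made.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

A particle immersed in a liquid crystal above the nematic-to-isotropic transition orders the fluid in a thin corona around its surface. Overlapping coronas produce an attraction, and physicists have predicted that it can make a suspension flocculate \cite{BSZ,GFS,St}. Golovaty, Taylor, Venkatraman and Zarnescu \cite{GTVZ} began the rigorous study of these paranematic interactions. They computed the interaction energy of two discs in a linearized planar model, simulated the aggregates formed under the resulting pair potential, and named the Landau--de Gennes model as a long-term goal. In the nematic phase, the far field of one particle is analysed in \cite{ABLV}, and the Coulomb-type interaction of several particles in \cite{BLSV}. In all of these theorems the positions of the particles are prescribed.

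Here we let the particles move, and we ask which structure they form. We work with the nonlinear Landau--de Gennes energy in three dimensions. Let $\So$ be the space of symmetric traceless $3\times3$ matrices, with the Frobenius norm, and set
\[
f(Q)=\frac12|Q|^2-\frac\alpha3\tr Q^3+\frac\beta4|Q|^4,\qquad G(\nu)=\nu\otimes\nu-\frac13\mathrm{Id}\quad(\nu\in\mathbb S^2).
\]
The particles are closed unit balls $B(x)$. The coherence length is $\e$, which corresponds to $\e^2$ in \cite{GTVZ}. We fix any $b>0$ and keep the surfaces at least $2b\e$ apart, as a thin steric coating would. Thus a \emph{packing} is a set $X\subset\R^3$ whose points have mutual distances at least
\[
r_0:=2+2b\e .
\]
For finite $X$ we put $\Omega_X=\R^3\setminus\bigcup_{x\in X}B(x)$ and
\begin{equation}\label{e.E}
E(X)=\min\int_{\Omega_X}\Big(\frac\e2|\nabla Q|^2+\frac1\e f(Q)\Big).
\end{equation}
The minimum is over $Q\in H^1(\Omega_X;\So)$ with $Q(x+\nu)=sG(\nu)$ for all $x\in X$ and $\nu\in\mathbb S^2$. The anchoring is homeotropic if $s>0$ and planar if $s<0$. Throughout we assume
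\begin{equation}\label{e.H}
s\neq0,\qquad \alpha^2\le24\beta,\qquad |\alpha s|\le\tfrac12 .
\end{equation}

A \emph{Barlow packing} is a stack of triangular lattices of side $r_0$, called layers. They lie in parallel planes at spacing $\sqrt{2/3}\,r_0$, and every point lies over the centre of a triangle of the preceding layer. We call the direction normal to the layers vertical. If each layer is a vertical translate of the layer two steps below, we have a \emph{hexagonal close packing} (hcp). If none is, we have the face-centred cubic packing (fcc).

Write $B_R(x)$ for an open ball and $B_R=B_R(0)$. We will see that every periodic packing $X$ has an energy per particle
\[
\bar e(X)=\lim_{L\to\infty}\frac{E(X\cap B_L)}{\#(X\cap B_L)} .
\]
Its value for hcp is denoted by $e_\hcp$. Our first result identifies the ground state energy up to surface order.

\begin{theorem}\label{t.energy}
Assume \eqref{e.H} and let $b>0$. There are $\e_0,c,C>0$, depending only on $\alpha,\beta,s,b$, such that for every $\e\in(0,\e_0)$ and every $N\ge1$,
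\[
c\,\e N^{2/3}\le \inf\{E(X):X\text{ a packing},\ \#X=N\}-Ne_\hcp\le C\e N^{2/3}.
\]
\end{theorem}

The second result concerns the positions. Let $\delta_R(X,Y;x)$ be the smallest $\delta$ such that every point of $X\cap B_R(x)$ is within $\delta$ of $Y$ and every point of $Y\cap B_R(x)$ is within $\delta$ of $X$. For $x\in X$ define
\[
D_R(x,X)=\min\Big\{1,\ \inf_{H}\delta_R(X,H;x)\Big\},
\]
where $H$ runs over the hexagonal close packings containing $x$. Finally, set
\[
d_*=4\sqrt{2/3}-2\approx1.266 .
\]

\begin{theorem}\label{t.structure}
In the setting of Theorem~\ref{t.energy}, the following hold for every $\e\in(0,\e_0)$.
\begin{enumerate}
\item[(i)] For every packing $X$ of $N$ particles and every $R\ge1$,
\[
\sum_{x\in X}D_R(x,X)\le CR^5\e^{-1}e^{d_*/\e}\big(E(X)-Ne_\hcp\big).
\]
\item[(ii)] Every periodic packing satisfies $\bar e(X)\ge e_\hcp$, with equality only if $X$ is an hcp.
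\item[(iii)] We have $c\,\e e^{-d_*/\e}\le\bar e(\mathrm{fcc})-e_\hcp\le C\e e^{-d_*/\e}$.
\end{enumerate}
\end{theorem}

In particular, fix $\e<\e_0$, $R$ and $\delta>0$, and let $X$ minimize the energy of $N$ particles up to an error $O(N^{2/3})$. Then all but $O(N^{2/3})$ particles have an $R$-neighbourhood that is $\delta$-close to a perfect hcp crystal.

\begin{remark}
For the bulk potential $\frac {\mathsf A}2\tr Q^2-\frac {\mathsf B}3\tr Q^3+\frac {\mathsf C}4|Q|^4$, the inequalities in \eqref{e.H} read $\mathsf B^2\le24\mathsf A\mathsf C$ and $2|\mathsf Bs|\le \mathsf A$. The first says that the temperature is at or above the superheating limit of the nematic phase. The second limits the order imposed at the surface. Both hold for any given $s$ once the temperature is high enough, and the quartic term may be arbitrarily large. The quadratic model $\alpha=\beta=0$ is included.

We do not treat bare contact ($b=0$), capillary bridges close to the transition \cite{SFY}, or thermal motion of the particles. We also leave open the planar problem with rotating particles simulated in \cite{GTVZ}. The threshold $\e_0$ comes from compactness arguments and is not explicit.
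\end{remark}

These theorems are instances of the crystallization problem surveyed in \cite{BL}. In the plane it has been solved for several pair potentials \cite{HR,Th} and for a Wasserstein interaction \cite{BPT}. In three dimensions, S\"ut\H o \cite{Su} found pair potentials with highly degenerate ground states, and Flatley and Theil \cite{FT} proved fcc crystallization with the help of a three-body potential that imposes the local geometry. Other results compare lattices only \cite{LW}, or confine the particles to fcc or hcp sites from the start \cite{CKL}. In \eqref{e.E} the interaction cannot be chosen: it is determined by a nonlinear system of PDE and has infinite range and terms of every order in the number of particles. We know of no earlier proof of crystallization for colloids in a continuum theory of liquid crystals.

The general scheme of local energies, defects and rigidity goes back to \cite{Th,FT}. It is also observed in \cite{FT} that hcp and fcc first differ at the distances $\sqrt{8/3}\,r_0$ and $\sqrt3\,r_0$. In place of a three-body potential we use Hales' theorem on packings with twelve neighbours \cite{Ha}, whose proof is computer assisted.

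The main difficulty is the size of the effect that selects the crystal. A contact is worth an energy of order $\e$, but all Barlow packings have the same number of contacts. Our general bound on the many-body terms is far larger than $e^{-d_*/\e}$, so these terms cannot be discarded. Three ingredients deal with this.

First, a Hardy inequality shows that the coronas do not slow the decay of perturbations, so Agmon's method \cite{Ag} yields the sharp exponential rate. Second, we express the interaction of two particles, in the presence of any others, as a Wronskian on their bisecting plane. This is a nonlinear analogue of a formula from semiclassical tunnelling \cite{HS}. It shows that two spheres facing each other through the opening in a layer attract, to leading order, as if they were alone. Such pairs favour hcp. Third, we distribute the energy among the particles by Shapley's rule \cite{Sh}. With this choice the larger many-body terms are exactly the same in all Barlow packings.

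Section~\ref{s.screen} contains the PDE estimates, Section~\ref{s.two} treats two particles, and Section~\ref{s.many} treats many. Section~\ref{s.geom} is geometric, and the theorems are proved in Section~\ref{s.proof}. The appendices concern the bulk potential and a single particle.

\section{Screening estimates for the order parameter}\label{s.screen}

From now on $c,C>0$ depend only on $\alpha,\beta,s,b$ unless stated otherwise, and $\e$ is small in terms of these quantities. We write $F\asymp F'$ if $cF'\le F\le CF'$. A \emph{configuration} is a set with mutual distances at least $2+b\e$. Every packing is a configuration, and the extra room will allow us to move particles. Until Section~\ref{s.local}, configurations are finite. We put $E(\emptyset)=0$ and
\[
d_x(p)=(|p-x|-1)_+,\qquad d_Z=\min_{z\in Z}d_z,\qquad [v]=|v|+\e|\nabla v| .
\]
A configuration has at most $C(1+R)^3$ points in a ball of radius $R$. Moreover, distinct points $x_1,x_2,x_3$ of a configuration satisfy $12\le\sum_{i<j}|x_i-x_j|^2\le3\sum_i|x_i-p|^2$ for every $p$. Hence
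\begin{equation}\label{e.three}
\max(d_{x_1},d_{x_2},d_{x_3})\ge2/\sqrt3-1>0.15\quad\text{everywhere}.
\end{equation}
For small $\e$ it follows that the function $\Theta_X=\sum_{x\in X}e^{-0.9d_x/\e}$ satisfies
\begin{equation}\label{e.Theta}
\Theta_X\le2.1,\qquad \Theta_X\le Ce^{-d_X/2\e}.
\end{equation}

We write $F=O_*(e^{-\rho/\e})$ if for every $\lambda\in(0,1)$ there are $C_\lambda$ and $k$ such that
\[
|F|\le C_\lambda\e^{-k}e^{-\lambda\rho/\e},
\]
uniformly in $\e$, the configuration and the point. Giving up a little of $\lambda$, we obtain two rules. First, $\sum_{z\in Z}O_*(e^{-d_z/\e})=O_*(e^{-d_Z/\e})$. Second, if $\rho\ge d_x$ for some $x$, then the integral of $O_*(e^{-\rho/\e})$ over a subset of $\R^3$, of a plane or of a unit sphere is $O_*(e^{-\inf\rho/\e})$, the infimum being over that subset.

Let $M=|s|\sqrt{2/3}$ be the norm of the boundary data. In Appendix~\ref{a.pot} we check that \eqref{e.H} implies, for all $Q\in\So$,
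\begin{equation}\label{e.f}
Df(Q):Q\ge\Big(1-\frac{|Q|}{6M}\Big)_+|Q|^2,\qquad D^2f(Q)\ge1-\frac{|Q|}{3M}.
\end{equation}

\begin{lemma}\label{l.exist}
For every configuration $X$, problem \eqref{e.E} has a unique minimizer $Q_X$ with $|Q_X|\le M$. It is smooth up to the boundary, solves $\e^2\Delta Q_X=Df(Q_X)$, and satisfies
\[
|Q_X|\le M\Theta_X,\qquad [Q_X]\le C\Theta_X .
\]
\end{lemma}

\begin{proof}
By \eqref{e.f}, $f$ is nondecreasing along rays, so radial truncation at $M$ does not increase the energy. On $\{|Q|\le M\}$ we have $D^2f\ge2/3$. This gives existence and uniqueness. The minimizer is a bounded $H^1$ solution, so it is smooth and tends to zero at infinity.

Where $Q_X\neq0$ we have $\e^2\Delta|Q_X|\ge\frac56|Q_X|$. On the other hand,
\begin{equation}\label{e.lap}
\e^2\Delta e^{-0.9d_x/\e}=\Big(0.81-\frac{1.8\,\e}{|p-x|}\Big)e^{-0.9d_x/\e}\quad\text{outside }B(x).
\end{equation}
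Since $\Theta_X\ge1$ on $\partial\Omega_X$, the maximum principle gives $|Q_X|\le M\Theta_X$.

After dilation by $1/\e$, the balls are at least $b$ apart, and their boundaries and the boundary data are uniformly smooth. Interior and boundary $W^{2,q}$ estimates therefore hold on the scale $\e$ with uniform constants. They give the gradient bound.
\end{proof}

The rate $0.9$ is not enough for our purposes. The next lemma recovers the rate $1$, although $D^2f(Q_X)$ may be smaller than $1$ near the particles.

\begin{lemma}\label{l.agmon}
Let $A$ be a field of symmetric endomorphisms of $\So$ with $|A|\le C$ and $A\ge1-\Theta_X/3$. Let $\rho$ be $1$-Lipschitz, with $\rho\ge d_x$ for some $x$. If $v\in H^1_0(\Omega_X;\So)$ and
\[
-\e^2\Delta v+Av=h=O_*(e^{-\rho/\e}),
\]
then $[v]=O_*(e^{-\rho/\e})$ in $\overline{\Omega}_X$.
\end{lemma}

\begin{proof}
\step1 Let $\psi=1-0.45\,\Theta_X$. By \eqref{e.Theta}, $0.05\le\psi\le1$. By \eqref{e.lap}, for $\e\le0.03$,
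\[
-\e^2\Delta\psi\ge0.45\,(0.81-1.8\e)\Theta_X\ge\tfrac13\Theta_X\psi .
\]
For $u\in C_c^\infty(\Omega_X)$ we have $\int|\nabla u|^2+\frac{\Delta\psi}{\psi}|u|^2=\int\psi^2|\nabla(u/\psi)|^2\ge0$. Therefore
\begin{equation}\label{e.hardy}
\int_{\Omega_X}\e^2|\nabla u|^2+Au:u\ge\int_{\Omega_X}|u|^2\qquad\text{for all }u\in H^1_0(\Omega_X;\So).
\end{equation}

\step2 Fix $\lambda<1$ and let $\phi=\min(\lambda\rho/\e,m)$. Testing the equation with $e^{2\phi}v$ and applying \eqref{e.hardy} to $u=e^\phi v$, we find
\[
(1-\lambda^2)\|e^\phi v\|_{L^2}^2\le\|e^\phi h\|_{L^2}\|e^\phi v\|_{L^2}.
\]
Since $\rho\ge d_x$, the bound on $h$ with an exponent larger than $\lambda$ gives $\|e^\phi h\|_{L^2}\le C_\lambda\e^{-k}$. Letting $m\to\infty$, we obtain $\|e^{\lambda\rho/\e}v\|_{L^2}\le C_\lambda\e^{-k}$. We conclude with the local estimate
\[
[v](p)\le C\e^{-3/2}\|v\|_{L^2(\Omega_X\cap B_\e(p))}+C\sup_{\Omega_X\cap B_\e(p)}|h| .\qedhere
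\]
\end{proof}

We write $Q_x$ for $Q_{\{x\}}$, and $Z\cup x$ for $Z\cup\{x\}$. By Appendix~\ref{a.one}, $[Q_x]\le Ce^{-d_x/\e}$.

\begin{lemma}\label{l.add}
Let $Z\cup x$ be a configuration with $x\notin Z\neq\emptyset$, and let
\begin{equation}\label{e.rho}
\rho(p)=\inf_{q\in\R^3}\Big\{|p-q|+d_x(q)+\tfrac12d_Z(q)\Big\}.
\end{equation}
Then, in $\overline\Omega_{Z\cup x}$,
\[
[Q_{Z\cup x}-Q_Z-Q_x]=O_*(e^{-\rho/\e}),\qquad [Q_{Z\cup x}-Q_Z]=O_*(e^{-d_x/\e}).
\]
\end{lemma}

\begin{proof}
The function $\rho$ is $1$-Lipschitz and $d_x\le\rho\le d_x+\frac12d_Z$. The difference $\zeta=Q_{Z\cup x}-Q_Z-Q_x$ solves
\[
-\e^2\Delta\zeta+A\zeta=Df(Q_Z)+Df(Q_x)-Df(Q_Z+Q_x),
\]
where $A$ is the average of $D^2f$ along the segment from $Q_Z+Q_x$ to $Q_{Z\cup x}$. Both endpoints have norm at most $M\Theta_{Z\cup x}$, so $A\ge1-\Theta_{Z\cup x}/3$ by \eqref{e.f}. The right-hand side is bounded by $C|Q_Z||Q_x|\le Ce^{-\rho/\e}$.

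Choose cutoffs $\chi_x$ and $\chi_Z$ on the scale $\e$, equal to one on $B(x)$ and on the balls of $Z$ respectively, and supported within $b\e/2$ of these sets. Put $\zeta_0=\chi_xQ_Z+\chi_ZQ_x$. Then $\zeta+\zeta_0\in H^1_0(\Omega_{Z\cup x})$. The equations for $Q_Z$ and $Q_x$, together with Lemma~\ref{l.exist} and \eqref{e.Theta}, give $[\zeta_0]+\e^2|\Delta \zeta_0|\le Ce^{-\rho/\e}$. Lemma~\ref{l.agmon}, applied to $\zeta+\zeta_0$, yields the first estimate. The second follows since $\rho\ge d_x$.
\end{proof}

Let $j_X$ be the integrand in \eqref{e.E} evaluated at $Q_X$, extended by zero inside the balls. Let $T_X$ be the stress tensor,
\[
(T_X)_{kl}=\e\,\partial_kQ_X:\partial_lQ_X-j_X\delta_{kl}.
\]
It is divergence free in $\Omega_X$. For every $Z\subset X$,
\begin{equation}\label{e.jT}
j_X-j_{X\setminus Z}=O_*(e^{-d_Z/\e})\ \text{ in }\R^3,\qquad T_X-T_{X\setminus Z}=O_*(e^{-d_Z/\e})\ \text{ in }\overline\Omega_X .
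\end{equation}
Indeed, for $Z=\{z\}$ this follows from Lemma~\ref{l.add} in $\overline\Omega_X$. In $B(z)$ we have $d_z=0$ and the densities are $O(1/\e)$, and in the other balls both densities vanish. For general $Z$ we remove the particles one at a time and sum.

Finally, $E$ is a $C^1$ function of the positions, with
\begin{equation}\label{e.force}
\nabla_zE(X)=\int_{\partial B(z)}T_X\nu ,
\end{equation}
where $\nu$ is the outer normal of the ball. To see this, pull back the energy by $\mathrm{id}+t\xi$, where $\xi$ has compact support, is constant near $B(z)$ and vanishes near the other balls. The resulting functionals depend smoothly on $t$ and are uniformly convex on $\{|Q|\le M\}$. Their minimum is therefore differentiable, with derivative $-\int T_X:\nabla\xi$ at $t=0$. An integration by parts gives \eqref{e.force}.

\section{Two particles and the pair potential}\label{s.two}

The energy $E$ is invariant under isometries. We may therefore define $E_1=E(\{x\})$ and
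\[
V(|x-z|)=E(\{x,z\})-2E_1 .
\]
The next lemma shows that two particles are pressed against the hard core by a force of order one. Its proof uses Derjaguin's picture of the gap as a family of slabs.

\begin{lemma}\label{l.pair}
For $r\ge2+b\e$ we have $|V(r)|+\e|V'(r)|\le C\e e^{-(r-2)/2\e}$. Moreover, there is $c_0>0$ such that, with $V(\infty)=0$,
\begin{equation}\label{e.sticky}
V(r)-V(r_0)\ge c_0\min(r-r_0,\e)\qquad\text{for all }r\in[r_0,\infty].
\end{equation}
\end{lemma}

\begin{proof}
\step1 Put the particles at $x=-\frac r2n$ and $z=\frac r2n$, where $|n|=1$, and let $\Pi=n^\perp$. By \eqref{e.force} and the divergence theorem in a half-space,
\begin{equation}\label{e.Vprime}
V'(r)=\int_\Pi\big(j_{\{x,z\}}-\e|\partial_nQ_{\{x,z\}}|^2\big).
\end{equation}
By Lemma~\ref{l.exist}, the integrand is bounded by $C\e^{-1}e^{-1.8d_x/\e}$. Hence $|V'(r)|\le Cre^{-0.9(r-2)/\e}\le Ce^{-(r-2)/2\e}$. By \eqref{e.jT}, $j_{\{x,z\}}-j_{\{x\}}-j_{\{z\}}=O_*(e^{-\max(d_x,d_z)/\e})$. Thus $V(r)\to0$ as $r\to\infty$, and the bound on $V$ follows by integration.

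\step2 We claim that for every $K>2b$ there is $c_K>0$ such that $V'\ge c_K$ on $[r_0,2+K\e]$, once $\e$ is small in terms of $K$. It suffices to show that $V'(r)$ has a positive limit along any sequence with $\e\to0$ and $(r-2)/\e\to h\in[2b,K]$.

Fix $\xi\in\Pi$ and consider $y\mapsto Q_{\{x,z\}}(\sqrt\e\,\xi+\e y)$. The domains converge to the slab $|y\cdot n|<(h+|\xi|^2)/2$. The boundary data converge on both faces to the same matrix $sG(n)=sG(-n)$. By elliptic estimates, a subsequence converges to a solution $q_\xi$ of $\Delta q=Df(q)$ in the slab, with these boundary values and with $|q|\le M$.

Two such solutions satisfy $\Delta|q-\tilde q|^2\ge\frac43|q-\tilde q|^2$, so they coincide. Hence the whole sequence converges, and $q_\xi$ is an even function of $y\cdot n$ alone. In particular $q_\xi'(0)=0$. Then $q_\xi(0)\ne0$, since otherwise $q_\xi$ would vanish identically.

In the variable $\xi$, the integrand of \eqref{e.Vprime} times the Jacobian $\e$ converges to $f(q_\xi(0))>0$. It is bounded by $Ce^{-c\min(|\xi|,|\xi|^2)}$. Dominated convergence proves the claim.

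\step3 Let $c'=c_{2b+1}$. Step 2 gives \eqref{e.sticky} on $[r_0,r_0+\e]$ with the constant $c'$. For $r>r_0+\e$ and any fixed $K>2b+1$, Steps 1 and 2 give
\[
V(r)-V(r_0)\ge c'\e-\int_{2+K\e}^\infty|V'|\ge c'\e-C\e e^{-K/2}.
\]
We choose $K$ large and take $c_0=c'/2$.
\end{proof}

\section{Interaction energies of many particles}\label{s.many}

\subsection{A pair in the presence of other particles}

For a configuration consisting of $Z$ and two further points $x,z$, define
\[
I(x,z\,|\,Z)=E(Z\cup\{x,z\})-E(Z\cup x)-E(Z\cup z)+E(Z).
\]
Thus $I(x,z\,|\,\emptyset)=V(|x-z|)$. The estimates below are uniform in $Z$.

\begin{lemma}\label{l.many}
The difference $J=I(x,z\,|\,Z)-V(|x-z|)$ satisfies $|J|+|\nabla_zJ|\le e^{-|x-z|/20\e}$.
\end{lemma}

\begin{proof}
Assume $Z\neq\emptyset$ and let $\mu=\max(d_x,d_z,d_Z)$. By \eqref{e.three}, $\mu\ge0.15$, so $|x-z|\le2+2\mu\le16\mu$.

The quantity $J$ is the integral of an alternating sum of eight densities $j$, obtained by including or omitting $x$, $z$ and the whole of $Z$. These can be grouped into four differences in three ways. By \eqref{e.jT}, the sum is therefore $O_*(e^{-\mu/\e})$.

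By \eqref{e.force}, $\nabla_zJ$ is the integral over $\partial B(z)$ of an alternating sum of four terms $T\nu$, obtained by including or omitting $x$ and $Z$. Since $d_z=0$ there, this sum is also $O_*(e^{-\mu/\e})$. Both integrals are thus $O_*(e^{-|x-z|/16\e})$, and $|x-z|\ge2$ lets us absorb the powers of $\e$.
\end{proof}

To distinguish between stackings we need the exact rate. Set
\[
r_*=\sqrt{8/3}\,r_0,\qquad \tau=-V(r_*).
\]

\begin{lemma}\label{l.sharp}
Let $d=|x-z|-2$.
\begin{enumerate}
\item[(a)] We have $I(x,z\,|\,Z)=O_*(e^{-d/\e})$.
\item[(b)] We have $\tau\asymp\e e^{-d_*/\e}$. If $|x-z|=r_*$ and all points of $Z$ are at distance at least $1.15$ from the segment $[x,z]$, then $I(x,z\,|\,Z)=-\tau+o(\tau)$ as $\e\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\step1 Let $\Pi$ be the bisecting plane of $[x,z]$, and let $n$ be its unit normal pointing towards $z$. Let $\Pi_x\ni x$ and $\Pi_z\ni z$ be the two half-spaces. Write
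\[
u_0=Q_Z,\quad u_1=Q_{Z\cup x},\quad u_2=Q_{Z\cup z},\quad u_3=Q_{Z\cup\{x,z\}},
\]
and $\omega(u,v)=\partial_nu:v-\partial_nv:u$. We claim that
\begin{equation}\label{e.wronskian}
I(x,z\,|\,Z)=\frac\e2\int_{\Pi\cap\Omega_Z}\omega(u_1-u_2,\,u_3-u_0)+O_*(e^{-3d/2\e}).
\end{equation}

Let $(u,v)$ be $(u_1,u_3)$ or $(u_0,u_2)$. In $\Pi_x$ the two maps have the same domain and agree on the spheres. Moreover $v-u=O_*(e^{-d_z/\e})$, and $d_z\ge d/2$ there. We use
\begin{align*}
|\nabla v|^2-|\nabla u|^2&=\nabla(u+v):\nabla(v-u),\\
f(v)-f(u)&=\tfrac12\big(Df(u)+Df(v)\big):(v-u)+O(|v-u|^3).
\end{align*}
Integrating by parts and using the equations for $u$ and $v$, we find that the energy of $v$ in $\Pi_x$ exceeds that of $u$ by
\[
\frac\e2\int_{\Pi\cap\Omega_Z}\big(\partial_nv:v-\partial_nu:u+\omega(u,v)\big)+O_*(e^{-3d/2\e}).
\]
The same holds in $\Pi_z$, with the opposite sign, for the pairs $(u_2,u_3)$ and $(u_0,u_1)$. In the combination that defines $I$, all terms $\partial_nu_i:u_i$ cancel. What remains is
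\[
\omega(u_1,u_3)-\omega(u_0,u_2)-\omega(u_2,u_3)+\omega(u_0,u_1)=\omega(u_1-u_2,\,u_3-u_0).
\]
This proves \eqref{e.wronskian}. On $\Pi$ we have $d_x=d_z\ge d/2$, and by Lemma~\ref{l.add} the integrand in \eqref{e.wronskian} is $O_*(e^{-2d_x/\e})$. Part (a) follows.

\step2 Assume the hypotheses of (b), and let $o$ be the midpoint of $[x,z]$. Consider the function $\rho$ in \eqref{e.rho}, for the particle $x$ and a nonempty set $Z'\subset Z\cup z$. We have $d_{Z'}\ge0.15$ on the segment $[o,x]$, and $|o-q|+d_x(q)\ge d/2$ for all $q$.

If $q$ is within $0.1$ of $[o,x]$, then $\frac12d_{Z'}(q)\ge0.025$. Otherwise $|o-q|+|q-x|$ exceeds $|o-x|$ by a fixed positive amount. Hence $\rho(o)\ge d/2+2\kappa$ for an absolute constant $\kappa\in(0,0.1)$. The same holds with $x$ and $z$ exchanged.

Apply Lemma~\ref{l.add} to $u_1-u_0$, $u_2-u_0$ and $u_3-u_2$. In $B_\kappa(o)$ we obtain
\[
[u_1-u_2-(Q_x-Q_z)]+[u_3-u_0-(Q_x+Q_z)]=O_*(e^{-(d/2+\kappa)/\e}).
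\]
On $\Pi\setminus B_\kappa(o)$ we have $d_x\ge d/2+\kappa^2/5$. Hence \eqref{e.wronskian} becomes
\begin{equation}\label{e.tau0}
I(x,z\,|\,Z)=-\tau_0+O_*(e^{-(d+\kappa^2/5)/\e}),\qquad \tau_0:=-\e\int_{\Pi\cap B_\kappa(o)}\omega(Q_x,Q_z).
\end{equation}
Note that $\tau_0$ does not depend on $Z$.

\step3 For $p\in\Pi\cap B_\kappa(o)$ put $r=|p-x|=|p-z|$, $\nu_x=(p-x)/r$ and $\nu_z=(p-z)/r$. By Appendix~\ref{a.one}, $Q_x=\varphi(r)G(\nu_x)$, with $|\varphi|\asymp e^{-(r-1)/\e}$ and $\e\varphi'=-(1+O(\e))\varphi$. Since $\nu_z\cdot n=-\nu_x\cdot n$,
\[
-\e\,\omega(Q_x,Q_z)=2\varphi^2\Big((\nu_x\cdot n)\big((\nu_x\cdot\nu_z)^2-\tfrac13\big)+O(\e)\Big)\asymp e^{-2(r-1)/\e},
\]
because $\nu_x\cdot n$ and $|\nu_x\cdot\nu_z|$ exceed $0.9$. Integration gives $\tau_0\asymp\e e^{-d/\e}$, and $d=d_*+O(\e)$. Taking $\lambda$ close to $1$, we see that the error in \eqref{e.tau0} is $o(\tau_0)$. The case $Z=\emptyset$ gives $\tau=\tau_0+o(\tau_0)$, and (b) follows.
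\end{proof}

\subsection{The energy carried by one particle}\label{s.local}

Define the cluster energies
\[
\Phi(A)=\sum_{A'\subset A}(-1)^{\#(A\setminus A')}E(A'),
\]
so that $E(X)=\sum_{A\subset X}\Phi(A)$. By inclusion and exclusion,
\begin{equation}\label{e.mobius}
I(x,z\,|\,Z)=\sum_{A\subset Z}\Phi(A\cup\{x,z\}),\qquad \Phi(A\cup\{x,z\})=\sum_{Z\subset A}(-1)^{\#(A\setminus Z)}I(x,z\,|\,Z).
\end{equation}
We share each cluster energy equally among its members:
\[
e(x,X)=\sum_{x\in A\subset X}\frac{\Phi(A)}{\#A},\qquad\text{so that}\qquad E(X)=\sum_{x\in X}e(x,X).
\]

The kissing number in $\R^3$ is twelve \cite{SW}. By compactness there is $\eta\in(0,0.1)$ such that, in any set with mutual distances at least $2$, no point has more than twelve others within distance $2+2\eta$. Fix a smooth function $\chi$ with values in $[0,1]$, equal to $1$ for $r\le2+\eta$ and to $0$ for $r\ge2+2\eta$. We define $W$ by
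\begin{equation}\label{e.W}
e(x,X)=E_1+\frac12\sum_{z\in X\setminus x}(\chi V)(|x-z|)+W(x,X).
\end{equation}

\begin{lemma}\label{l.W}
For distinct points $x,z$ of a finite configuration $X$,
\[
|W(x,X)-W(x,X\setminus z)|+|\nabla_zW(x,X)|\le e^{-c|x-z|/\e}.
\]
\end{lemma}

\begin{proof}
Let $Z_t$ be a random subset of $X\setminus\{x,z\}$ that contains each point independently with probability $t$. By \eqref{e.mobius}, $\mathbb E\,I(x,z\,|\,Z_t)=\sum_At^{\#A}\Phi(A\cup\{x,z\})$. Hence
\[
e(x,X)-e(x,X\setminus z)=\int_0^1t\,\mathbb E\,I(x,z\,|\,Z_t)\,dt .
\]
With $r=|x-z|$, this gives
\[
W(x,X)-W(x,X\setminus z)=\int_0^1t\,\mathbb E\big(I(x,z\,|\,Z_t)-V(r)\big)\,dt+\tfrac12(1-\chi(r))V(r).
\]
Since $W(x,X\setminus z)$ does not depend on $z$, both bounds follow from Lemmas~\ref{l.many} and~\ref{l.pair}.
\end{proof}

By Lemma~\ref{l.W}, $W$ extends to infinite configurations by exhaustion, and so does $e$, through \eqref{e.W}. Suppose that $X$ is a packing and $X\cap B_L\subset X'\subset X\cap\overline B_L$. Summing over the removed particles and using $|V|\le C\e$, we obtain
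\begin{equation}\label{e.surface}
\Big|E(X')-\sum_{x\in X'}e(x,X)\Big|\le C\e(1+L)^2 .
\end{equation}
Thus $\bar e(X)$ exists for periodic $X$, and it equals the average of $e(x,X)$ over a period. The symmetry group of an hcp $H$ is transitive on its points. Hence $W(x,H)=:W_\hcp$ is independent of $H$ and of $x\in H$, and
\begin{equation}\label{e.ehcp}
e(x,H)=e_\hcp=E_1+6V(r_0)+W_\hcp .
\end{equation}

\begin{lemma}\label{l.cont}
There is $c_1>0$ such that, with $\theta=e^{-c_1/\e}$, any two packings $X,Y$ containing $x$ satisfy
\[
|W(x,X)-W(x,Y)|\le\sum_{k\ge1}\theta^k\min\{1,\delta_k(X,Y;x)\}.
\]
\end{lemma}

\begin{proof}
Write $\delta_k=\delta_k(X,Y;x)$. This sequence is nondecreasing and $\delta_2=0$. Let $m$ be the largest integer with $\delta_m\le b\e/2$. If there is no largest one, we take any $m$ and let it tend to infinity at the end.

Each $z\in X':=X\cap B_m(x)$ is within $b\e/2$ of a unique $z'\in Y$. The map $z\mapsto z'$ is injective and fixes $x$, and its image $Y'$ contains $Y\cap B_{m-1}(x)$. The points of $X\setminus X'$ and $Y\setminus Y'$ are at distance at least $\max(2,m-1)\ge(m+1)/2$ from $x$. By Lemma~\ref{l.W}, removing them changes $W$ by at most
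\[
Ce^{-c(m+1)/\e}\le\tfrac12b\e\,\theta^{m+1}
\]
if $c_1$ is small. For maximal $m$, this is at most $\theta^{m+1}\min\{1,\delta_{m+1}\}$.

Now move each $z\in X'$ linearly to $z'$. All mutual distances remain at least $2+b\e$. The at most $Ck^3$ points with $k-1\le|z-x|<k$, other than $x$, move by at most $\delta_k$ and stay at distance at least $k/2$ from $x$. By Lemma~\ref{l.W} they contribute at most $Ck^3e^{-ck/\e}\delta_k\le\theta^k\delta_k$. We sum over $k\le m$.
\end{proof}

\subsection{Comparison of the close-packed stackings}

We record the distances in a Barlow packing. All squared distances are integer multiples of $r_0^2/3$, and for points in the same or adjacent layers they are integer multiples of $r_0^2$. Points that are at least two layers apart are at distance at least $\sqrt3\,r_0$, unless they are exactly two layers apart and vertically aligned. In that case their distance is $r_*$, and all other points are at distance at least $r_0/\sqrt3>1.15$ from the segment joining them.

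For a point $x$ of an arbitrary packing $X$, define
\[
a(x,X)=\#\big\{z\in X:\ \big||z-x|-r_*\big|\le0.05\big\}.
\]
In a Barlow packing, $a$ counts the vertically aligned points two layers above and below $x$. It therefore takes values in $\{0,1,2\}$. It equals $2$ everywhere in hcp and $0$ everywhere in fcc.

\begin{lemma}\label{l.stack}
Uniformly over Barlow packings $Y$ and points $x\in Y$,
\[
W(x,Y)=W_\hcp+\frac\tau2\big(2-a(x,Y)\big)+o(\tau).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{l.W}, we can fix $R\ge4$ so that removing the particles outside $B_R(x)$ changes $W$ by at most $e^{-2/\e}=o(\tau)$. The first two terms in \eqref{e.W} are the same for all Barlow packings. It thus suffices to study $e(x,Y\cap B_R(x))$, which is a sum of a bounded number of terms $\Phi(A)/\#A$.

Number the layers $Y_k$ so that $x\in Y_0$. The bilayers $Y_0\cup Y_1$ and $Y_0\cup Y_{-1}$, for all $Y$, are congruent by isometries that respect the marked point and its layer. Hence the sets $A$ contained in one of these two bilayers give a total contribution that is exactly independent of $Y$.

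Every other set $A$ contains points $y,z$ that are at least two layers apart. We use the second formula in \eqref{e.mobius} for this pair. If $|y-z|\ge\sqrt3\,r_0$, then $\Phi(A)=o(\tau)$ by Lemma~\ref{l.sharp}(a), since $2\sqrt3-2>d_*$. If $|y-z|=r_*$, then every $I(y,z\,|\,Z)$ in the sum equals $-\tau+o(\tau)$, by Lemma~\ref{l.sharp}(b). The alternating sum is then $o(\tau)$ unless $A=\{y,z\}$.

There are $a(x,Y)$ such pairs containing $x$, and each contributes $-\tau/2$. Comparing with hcp gives the result.
\end{proof}

\section{Geometry of nearly close-packed configurations}\label{s.geom}

We use the following solution of a conjecture of Fejes T\'oth. Another proof is given in \cite{BS}.

\begin{theorem}[Hales \cite{Ha}]\label{t.hales}
Let $Y\subset\R^3$ be a nonempty set with mutual distances at least $2$, in which every point has twelve others at distance exactly $2$. Then $\frac{r_0}2Y$ is a Barlow packing.
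\end{theorem}

For $x$ in a packing $X$, let $\ell_1(x)\le\ell_2(x)\le\dots$ be the distances to the other particles, with the value $\infty$ when there are too few. We measure the failure of contact, and mark the faults in the stacking, by
\[
\gamma(x)=\sum_{k=1}^{12}\min(\ell_k(x)-r_0,\e),\qquad \F=\{x\in X:a(x,X)\ne2\}.
\]
We also put $w(x)=\gamma(x)/\e+\mathbf 1_\F(x)$. For $U\subset\R^3$, we write $\gamma(U)$ and $w(U)$ for the sums over $X\cap U$.

\begin{lemma}\label{l.rigid}
For every $R\ge1$ there are $R'\ge R+6$ and $C_R$ such that the following holds when $\e$ is small in terms of $R$. If $x\in X$ and $\gamma(B_{R'}(x))<\e$, then some Barlow packing $Y\ni x$ satisfies
\[
\delta_R(X,Y;x)\le C_R\,\gamma(B_{R'}(x)).
\]
\end{lemma}

\begin{proof}
\step1 Given $\eta'>0$, we can choose $R'$ so that, for small $\e$, the hypothesis implies $\delta_{R+5}(X,Y;x)\le\eta'$ for some Barlow packing $Y\ni x$. Otherwise there are counterexamples with $x=0$, $\e\to0$ and $R'\to\infty$. In these, every particle in $B_{R'}$ has twelve others within distance $r_0+\e$. A subsequence converges locally to a set as in Theorem~\ref{t.hales}, which is a contradiction.

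\step2 The packing $Y$ is the vertex set of a face-to-face tiling by regular tetrahedra and octahedra of edge $r_0$. Let $K\subset B_{R+4}(x)$ be the set of vertices of the cells that meet $B_{R+1}(x)$.

Each cell is infinitesimally rigid \cite{De}. These cells are connected through common triangles, and two infinitesimal rigid motions that agree on a triangle coincide. Hence the framework formed by their edges is infinitesimally rigid. Up to similarity, only finitely many such frameworks occur for a given $R$.

For $y\in K$ let $z(y)$ be the point of $X$ within $\eta'$ of $y$. Choose an isometry $S$ minimizing $\sum_K|z(y)-Sy|^2$, and put $v(y)=S^{-1}z(y)-y$. Then $\max|v|\le C_R\eta'$, and $v$ is orthogonal to all infinitesimal rigid motions. Taking maxima over the edges $yy'$, we obtain
\begin{align*}
\max|v|&\le C_R\max\big|(v(y)-v(y'))\cdot(y-y')\big|\\
&\le C_R\max\big||z(y)-z(y')|-r_0\big|+C_R\max|v|^2 .
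\end{align*}
The last term is absorbed if $\eta'$ is small in terms of $R$.

We may also assume $r_0+2\eta'\le2+2\eta$. Then $z(y')$ is one of the twelve nearest neighbours of $z(y)$. Since $\gamma(z(y))<\e$, it follows that $0\le|z(y)-z(y')|-r_0\le\gamma(z(y))$. Hence $\max|v|\le C_R\gamma(B_{R'}(x))$.

Composing $S$ with a translation, we may assume $Sx=x$, at the cost of doubling the constant. Every point of $X\cap B_R(x)$ is of the form $z(y)$, and $K\supset Y\cap B_R(x)$. Thus $SY$ is the required packing.
\end{proof}

No distance in a Barlow packing other than $r_*$ lies within $0.19$ of $r_*$. Consequently, if $Y$ is a Barlow packing and $\delta_R(X,Y;x)\le0.02$, then
\begin{equation}\label{e.astable}
a(z,X)=a(y,Y)\quad\text{whenever }y\in Y\cap B_{R-5}(x),\ z\in X,\ |z-y|\le0.02 .
\end{equation}
We also note that every point of $\R^3$ is within $r_0/\sqrt2<1.5$ of any Barlow packing.

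Since the interaction has infinite range, we must compare $X$ with a single hcp at all distances.

\begin{lemma}\label{l.prop}
There is a constant $R_1$ such that, for every packing $X$ and every $x\in X$, some hcp $H_x\ni x$ satisfies
\[
\min\{1,\delta_k(X,H_x;x)\}\le Ck^2\,w(B_{k+R_1}(x))\qquad\text{for all integers }k\ge1 .
\]
\end{lemma}

\begin{proof}
\step1 Let $R'$ be given by Lemma~\ref{l.rigid} for $R=30$, and set $R_1=R'+2$. Suppose that $y\in X$ and $w(B_{R'}(y))<1$. Then $\gamma(B_{R'}(y))<\e$, and $B_{R'}(y)$ contains no point of $\F$.

Let $Y$ be the Barlow packing provided by Lemma~\ref{l.rigid}. By \eqref{e.astable}, $a=2$ at all points of $Y\cap B_{25}(y)$. Each layer meeting $B_{23}(y)$ contains such a point, so it is a vertical translate of the layers two steps above and below. Thus $Y$ agrees in $B_{23}(y)$ with an hcp $H_y\ni y$, and
\begin{equation}\label{e.Hy}
\delta_{20}(X,H_y;y)\le Cw(B_{R'}(y)).
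\end{equation}
For all other $y\in X$ we choose the hcp $H_y\ni y$ arbitrarily.

\step2 Let $\sigma=w(B_{k+R_1}(x))$. We may assume that $k^2\sigma$ is smaller than a suitable constant, since otherwise there is nothing to prove. Then \eqref{e.Hy} holds at every $y\in X\cap B_{k+2}(x)$, with right-hand side at most $C\sigma$.

Fix $p\in B_k(x)$ and let $p_i=x+\frac ik(p-x)$. Starting from $y_0=x$, we construct $y_i\in X$ with $|y_i-p_i|<2$. Given $y_i$, there is a point of $H_{y_i}$ within $1.5$ of $p_{i+1}$. By \eqref{e.Hy}, there is then a point $y_{i+1}\in X$ within distance less than $2$ of $p_{i+1}$. Note that $|y_{i+1}-y_i|<5$.

\step3 The point $y_i$ is an apex of a bipyramid in $H_{y_i}$, that is, of two regular tetrahedra of edge $r_0$ sharing a face. By \eqref{e.Hy} at $y_i$ and $y_{i+1}$, its five vertices are within $C\sigma$ of five points of $H_{y_{i+1}}$. Since squared distances are multiples of $r_0^2/3$, the two sets of five points have exactly the same mutual distances. The isometry $S_i$ taking the first set to the second satisfies
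\[
|S_iq-q|\le C\sigma(1+|q-y_i|)\qquad\text{for all }q\in\R^3 .
\]
An hcp is determined by any of its bipyramids. Indeed, the apexes are at distance $r_*$, so they are vertically aligned. The common face then generates a layer, and the apexes determine the adjacent layers. Hence $S_iH_{y_i}=H_{y_{i+1}}$.

The composition $S=S_{k-1}\cdots S_0$ maps $H_x$ to $H_{y_k}$. By induction on the number of factors, $|Sp-p|\le Ck^2\sigma\le1$. If $p\in X$, then \eqref{e.Hy} at $y_k$ gives
\[
\dist(p,H_x)=\dist(Sp,H_{y_k})\le Ck^2\sigma .
\]
If $p\in H_x$, then $Sp\in H_{y_k}\cap B_3(y_k)$, and \eqref{e.Hy} gives $\dist(p,X)\le Ck^2\sigma$.
\end{proof}

\section{Ground states}\label{s.proof}

Both theorems follow from one inequality.

\begin{proposition}\label{p.main}
For small $\e$, every packing $X$ of $N$ particles satisfies
\[
E(X)-Ne_\hcp\ge\frac{c_0}4\sum_{x\in X}\gamma(x)+\frac\tau4\,\#\F .
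\]
\end{proposition}

\begin{proof}
\step1 The number $(\chi V)(r)$ is a convex combination of $V(r)$ and $V(\infty)$. Hence \eqref{e.sticky} gives $(\chi V)(r)\ge V(r_0)+c_0\min(r-r_0,\e)$. Only the twelve nearest neighbours contribute to the sum in \eqref{e.W}. With \eqref{e.ehcp} we obtain
\begin{equation}\label{e.local}
e(x,X)-e_\hcp\ge\frac{c_0}2\gamma(x)+W(x,X)-W_\hcp .
\end{equation}

\step2 We first bound the last difference in a way that is useful far from $\F$. Combine Lemmas~\ref{l.cont} and~\ref{l.prop}. A particle $z$ contributes to the $k$-th term only if
\[
k\ge\max(1,|x-z|-R_1)\ge\frac{1+|x-z|}{R_1+2}.
\]
Absorbing powers of $k$ and $\e$, we find $c_2>0$ such that
\begin{equation}\label{e.far}
|W(x,X)-W_\hcp|\le\sum_{z\in X}e^{-c_2(1+|x-z|)/\e}\big(\gamma(z)+\mathbf 1_\F(z)\big).
\end{equation}

\step3 Near $\F$ we use the stacking energy. Fix an integer $R_2\ge6$ with $\sum_{k>R_2}\theta^k\le e^{-2/\e}$. Let $R_2'$ be the corresponding radius in Lemma~\ref{l.rigid}, and put $\Gamma(x)=\gamma(B_{R_2'}(x))$. We claim that
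\begin{equation}\label{e.near}
W(x,X)-W_\hcp\ge\frac\tau2\mathbf 1_\F(x)-o(\tau)-e^{-c/\e}\Gamma(x).
\end{equation}

If $\Gamma(x)<\e$, let $Y$ be given by Lemma~\ref{l.rigid}. Lemma~\ref{l.cont} gives $|W(x,X)-W(x,Y)|\le C\theta\Gamma(x)+e^{-2/\e}$. By \eqref{e.astable}, $a(x,X)=a(x,Y)\le2$, so \eqref{e.near} follows from Lemma~\ref{l.stack}.

If $\Gamma(x)\ge\e$, apply Lemma~\ref{l.cont} with any hcp through $x$. We get
\[
|W(x,X)-W_\hcp|+\tau\le2\theta+\tau\le e^{-c/\e}\Gamma(x),
\]
which again gives \eqref{e.near}.

\step4 Fix $R_3$ so large that, for every $z\in X$, the sum of $e^{-c_2(1+|x-z|)/\e}$ over the particles $x$ with $|x-z|>R_3$ is at most $e^{-2/\e}$. We use \eqref{e.near} for the particles within distance $R_3$ of $\F$. There are at most $C\,\#\F$ of them, and they include all of $\F$. For the remaining particles we use \eqref{e.far}. Summation gives
\[
\sum_{x\in X}\big(W(x,X)-W_\hcp\big)\ge\Big(\frac\tau2-o(\tau)\Big)\#\F-Ce^{-c/\e}\sum_{x\in X}\gamma(x).
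\]
All the radii are independent of $\e$ and $X$. Together with \eqref{e.local}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.energy}]
Let $H$ be an hcp. Choose $X$ with $\#X=N$ and $H\cap B_L\subset X\subset H\cap\overline B_L$, where $L\le CN^{1/3}$. The upper bound follows from \eqref{e.surface} and \eqref{e.ehcp}.

For the lower bound, let $X$ be any packing of $N$ particles. The set $\bigcup_{x\in X}B_3(x)$ has volume at least $4\pi N/3$, so its boundary has area at least $cN^{2/3}$ by the isoperimetric inequality. Hence, for at least $cN^{2/3}$ particles $x$, there is a point $p$ with $|p-x|=\dist(p,X)=3$.

Each such $x$ has $\Gamma(x)\ge\e$. Otherwise Lemma~\ref{l.rigid} would place a particle within distance $2$ of $p$. Therefore
\[
\sum_x\gamma(x)\ge c\sum_x\Gamma(x)\ge c\,\e N^{2/3},
\]
and Proposition~\ref{p.main} completes the proof.
\end{proof}

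\begin{proof}[Proof of Theorem~\ref{t.structure}]
Since $\tau\le\e$, Proposition~\ref{p.main} gives
\begin{equation}\label{e.wsum}
\sum_{x\in X}w(x)\le C\tau^{-1}\big(E(X)-Ne_\hcp\big).
\end{equation}
By Lemma~\ref{l.prop} with $k=\lceil R\rceil$, we have $\sum_xD_R(x,X)\le CR^5\sum_xw(x)$. As $\tau\asymp\e e^{-d_*/\e}$, this proves (i).

For (ii), apply \eqref{e.wsum} to $X\cap B_L$, divide by the number of particles and let $L\to\infty$. The function $w$ depends only on a bounded neighbourhood, so its average over a period of $X$ is at most $C\tau^{-1}(\bar e(X)-e_\hcp)$. Thus $\bar e(X)\ge e_\hcp$. If equality holds, then $w\equiv0$, and Lemma~\ref{l.prop} gives $X=H_x$.

Finally, Lemma~\ref{l.stack} with $a=0$ gives $\bar e(\mathrm{fcc})-e_\hcp=\tau+o(\tau)$, which proves (iii).
\end{proof}

\appendix

\section{Bounds on the Landau--de Gennes potential}\label{a.pot}

For $P\in\So$ one has $\tr P^4=\frac12|P|^4$. Hence the traceless part of $P^2$ has norm $|P|^2/\sqrt6$, and $|\tr(QP^2)|\le|Q||P|^2/\sqrt6$ for $Q\in\So$. It follows that
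\begin{align*}
Df(Q):Q&\ge\Big(1-\frac{|\alpha||Q|}{\sqrt6}+\beta|Q|^2\Big)|Q|^2,\\
D^2f(Q)[P,P]&=|P|^2-2\alpha\tr(QP^2)+\beta\big(|Q|^2|P|^2+2(Q:P)^2\big)\ge\Big(1-\frac{2|\alpha||Q|}{\sqrt6}\Big)|P|^2 .
\end{align*}
The bracket in the first line is nonnegative because $\alpha^2\le24\beta$. Since $|\alpha|M/\sqrt6=|\alpha s|/3\le1/6$, we obtain \eqref{e.f}.

\section{The corona of one particle}\label{a.one}

\begin{lemma}
We have $Q_x(x+r\nu)=\varphi(r)G(\nu)$, where
\[
\frac{r\varphi(r)}s\asymp e^{-(r-1)/\e}\quad\text{for }r\ge1,\qquad \e\varphi'=-(1+O(\e))\varphi\quad\text{for }r\ge\tfrac32 .
\]
Moreover $[Q_x]\le Ce^{-d_x/\e}$.
\end{lemma}

\begin{proof}
By uniqueness, $Q_x$ is equivariant under $O(3)$, which gives its form. Lemma~\ref{l.exist} gives $|\varphi|\le|s|e^{-0.9(r-1)/\e}$. The function $y=r\varphi/s$ satisfies $y(1)=1$, $y(\infty)=0$ and
\[
\e^2y''=qy,\qquad q=1+\frac{6\e^2}{r^2}-\frac\alpha3\varphi+\frac{2\beta}3\varphi^2\ge\frac56 .
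\]
Thus $y$ is positive and decreasing. The positive function $P=-\e y'/y$ solves $\e P'=P^2-q$.

If $P(r)^2>\sup_{[r,\infty)}q$, then $P$ blows up at a finite radius. If $P(r)^2<\inf_{[r,\infty)}q$, then $P$ becomes negative. Both are impossible, so
\[
|P(r)-1|\le C\big(\e^2r^{-2}+e^{-0.9(r-1)/\e}\big).
\]
In particular $\int_1^\infty|P-1|\,dr\le C\e$. All the claims follow from $y(r)=\exp\big(-\frac1\e\int_1^rP\big)$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Ag} S. Agmon, \emph{Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations}, Princeton University Press, 1982.

\bibitem{ABLV} S. Alama, L. Bronsard, X. Lamy, R. Venkatraman, Far-field expansions for harmonic maps and the electrostatics analogy in nematic suspensions, arXiv:2202.12794.

\bibitem{BL} X. Blanc, M. Lewin, The crystallization conjecture: a review, \emph{EMS Surv. Math. Sci.} 2 (2015).

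\bibitem{BS} K. B\"or\"oczky, L. Szab\'o, 12-neighbour packings of unit balls in $\mathbb E^3$, \emph{Acta Math. Hungar.} 146 (2015).

\bibitem{BSZ} A. Bor\v stnik, H. Stark, S. \v Zumer, Temperature-induced flocculation of colloidal particles immersed into the isotropic phase of a nematic liquid crystal, \emph{Phys. Rev. E} 61 (2000), 2831.

\bibitem{BPT} D. P. Bourne, M. A. Peletier, F. Theil, Optimality of the triangular lattice for a particle system with Wasserstein interaction, \emph{Comm. Math. Phys.} 329 (2014).

\bibitem{BLSV} L. Bronsard, X. Lamy, D. Stantejsky, R. Venkatraman, Interaction energies in nematic liquid crystal suspensions, preprint, 2025.

\bibitem{CKL} M. Cicalese, L. Kreutz, G. P. Leonardi, Emergence of Wulff-crystals from atomistic systems on the FCC and HCP lattices, arXiv:2204.12892.

\bibitem{De} M. Dehn, \"Uber die Starrheit konvexer Polyeder, \emph{Math. Ann.} 77 (1916).

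\bibitem{FT} L. Flatley, F. Theil, Face-centered cubic crystallization of atomistic configurations, \emph{Arch. Ration. Mech. Anal.} 218 (2015).

\bibitem{GFS} P. Galatola, J.-B. Fournier, H. Stark, Interaction and flocculation of spherical colloids wetted by a surface-induced corona of paranematic order, \emph{Phys. Rev. E} 67 (2003), 031404.

\bibitem{GTVZ} D. Golovaty, J. Taylor, R. Venkatraman, A. Zarnescu, Interaction energies in paranematic colloids, arXiv:2308.06331.

\bibitem{Ha} T. C. Hales, A proof of Fejes T\'oth's conjecture on sphere packings with kissing number twelve, arXiv:1209.6043, Theorem 1; together with \emph{Dense Sphere Packings}, Cambridge University Press, 2012, Section 1.3.

\bibitem{HR} R. C. Heitmann, C. Radin, The ground state for sticky disks, \emph{J. Stat. Phys.} 22 (1980).

\bibitem{HS} B. Helffer, J. Sj\"ostrand, Multiple wells in the semi-classical limit I, \emph{Comm. Partial Differential Equations} 9 (1984).

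\bibitem{LW} S. Luo, J. Wei, On exact solutions to three-dimensional Yukawa lattice model and BCC to FCC phase transitions, arXiv:2610.31456.

\bibitem{SW} K. Sch\"utte, B. L. van der Waerden, Das Problem der dreizehn Kugeln, \emph{Math. Ann.} 125 (1953).

\bibitem{Sh} L. S. Shapley, A value for $n$-person games, in \emph{Contributions to the Theory of Games II}, Princeton University Press, 1953.

\bibitem{St} H. Stark, Geometric view on colloidal interactions above the nematic-isotropic phase transition, \emph{Phys. Rev. E} 66 (2002), 041705.

\bibitem{SFY} H. Stark, J. Fukuda, H. Yokoyama, Capillary condensation in liquid-crystal colloids, \emph{Phys. Rev. Lett.} 92 (2004), 205502.

\bibitem{Su} A. S\"ut\H o, Crystalline ground states for classical particles, \emph{Phys. Rev. Lett.} 95 (2005), 265501.

\bibitem{Th} F. Theil, A proof of crystallization in two dimensions, \emph{Comm. Math. Phys.} 262 (2006).

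\end{thebibliography}

\end{document}
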